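\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\title{A Mackey deformation for Bernstein blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Xu}{X_{\mathrm{un}}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
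\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field. Aubert, Baum, Plymen and Solleveld conjectured that the K-theory of each Bernstein summand of $C^*_r(G)$ is the twisted equivariant K-theory of a compact torus. For general blocks this was known modulo torsion. We prove it over the integers, for every block and in every residue characteristic. The isomorphism comes from a Mackey deformation of the block, in which the reducibility points of parabolic induction are pushed onto the unitary axis.
\end{abstract}

\maketitle

Let $G$ be a connected reductive group over a non-archimedean local field. The Bernstein decomposition splits its reduced C*-algebra into summands $C^*_r(G)^\fs$, indexed by the inertial classes $\fs=[M,\sigma]$ of supercuspidal representations of Levi subgroups. Such a class determines a compact torus $\Xu$ of unramified characters of $M$, a finite group $\Gamma$ of affine transformations of $\Xu$, and a $2$-cocycle $\natural$ on $\Gamma$. All three can be read off from the normalizer of $M$. Aubert, Baum, Plymen and Solleveld conjectured that these data determine the K-theory of the summand \cite[Conjecture 5]{ABPS}. In the twisted form considered in \cite{SolHH}, the conjecture predicts an isomorphism
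\begin{equation}\label{conj}
\K_*\big(C(\Xu)\rtimes_\natural\Gamma\big)\;\cong\;\K_*\big(C^*_r(G)^\fs\big).
\end{equation}
This is a $p$-adic counterpart of the Connes--Kasparov isomorphism as it appears in the Mackey analogy \cite{Higson,Afg}, with the crossed product in the role of the motion group.

The case of $\mathrm{GL}_n$ goes back to Plymen \cite{Plymen}. Solleveld proved that the K-theory of the C*-algebra of an affine Hecke algebra does not depend on its parameters \cite{SolK}, which gives \eqref{conj} for the blocks described by such algebras. These descriptions usually come from types and are available under extra hypotheses, such as tameness \cite{AFMO}. For an arbitrary block, Solleveld showed that graded Hecke algebras provide local models \cite{SolEnd}, and he obtained \eqref{conj} modulo torsion by way of cyclic homology \cite{SolHH}. More recently, Clare and Crisp \cite{CC} studied the K-theory of the finer summands of $C^*_r(G)$ attached to discrete series of Levi subgroups. To our knowledge, the integral statement has remained open in general. Torsion does occur, as we illustrate at the end of the paper.

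In another setting, Gaudillot-Estrada \cite{GE} extended the Mackey analogy to $q$-deformed $\mathrm{SL}(2,\R)$. He replaces $q$ by $q^t$ and obtains an algebra that depends analytically on the parameters. Its fiber at $t=0$ is a crossed product of the functions on a compact space, and magnifying a fixed point of that space recovers the classical Mackey deformation. The associated C*-algebras are then described as operator fields subject to pointwise constraints, and the evaluations at $t=0$ and $t=1$ are shown to be isomorphisms in K-theory.

Our purpose is to prove \eqref{conj} for all $G$ and $\fs$ by carrying this scheme over to Bernstein blocks. There is no presentation in which one could substitute $q^t$ for $q$. We therefore describe the endomorphism algebra $E$ of a progenerator by conditions on zeros and residues, in the manner of Ginzburg, Kapranov and Vasserot \cite{GKV}, and we make the substitution in the positions of the zeros. The resulting analytic family has a completion $\cE$, with two evaluation maps
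$$C(\Xu)\rtimes_\natural\Gamma\ \xleftarrow{\ \ev_0\ }\ \cE\ \xrightarrow{\ \ev_1\ }\ A,$$
where $A$ is Morita equivalent to $C^*_r(G)^\fs$. We show that both maps induce isomorphisms in K-theory. In place of the filtration by minimal $K$-types used in \cite{Higson,GE}, we argue fiber by fiber over $\Xu/\Gamma$. This step, like the scaling of parameters itself, has a precedent in Solleveld's work on affine Hecke algebras \cite{SolK}, and we rely on his basis theorem for graded Hecke algebras. The new ingredient is the global family, which supplies a comparison map for an arbitrary block.

Section 1 collects two general tools. Section 2 introduces the algebras attached to a block and gives the residue description of $E$. The deformation is constructed in Section 3, and the conjecture is proved in Section 4.

Throughout, $F$ is a non-archimedean local field of any characteristic, and algebraic groups are identified with their groups of $F$-points. Parabolic induction $i_Q$ and Jacquet restriction $r_Q$ are normalized. Modules over endomorphism algebras and Hecke algebras are right modules.

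\section{Preliminaries on fields and graded Hecke algebras}

This section contains a criterion for a morphism of fields to be an isomorphism in K-theory, and the representation-theoretic result with which we will check it.

\subsection{Fields of Banach algebras}
Let $Y$ be a compact subset of a Euclidean space. A \emph{Banach algebra over $Y$} is a unital Banach algebra $\mathcal B$ with a bounded unital morphism from $C(Y)$ to its center. For $Y'\subset Y$ closed, let $I(Y')\subset C(Y)$ be the ideal of functions vanishing on $Y'$, and put
$$J(Y')=\overline{I(Y')\mathcal B},\qquad \mathcal B_{Y'}=\mathcal B/J(Y').$$
The following principle is well known for C*-algebras; compare \cite{Dadarlat}.

\begin{lemma}\label{fiberwise}
Let $\varphi:\mathcal B\to\mathcal B'$ be a bounded $C(Y)$-linear morphism of Banach algebras over $Y$. If $\varphi_y:\mathcal B_y\to\mathcal B'_y$ is an isomorphism in K-theory for every $y\in Y$, then so is $\varphi$.
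\end{lemma}

\begin{proof}
Cohen's factorization theorem gives $J(Y')=I(Y')\mathcal B$, hence $J(Y_1)+J(Y_2)=J(Y_1\cap Y_2)$. Approximate units give $J(Y_1)\cap J(Y_2)=J(Y_1\cup Y_2)$. So $\mathcal B_{Y_1\cup Y_2}$ is the pullback of the surjections of $\mathcal B_{Y_1}$ and $\mathcal B_{Y_2}$ onto $\mathcal B_{Y_1\cap Y_2}$. If $Y_n$ decreases to $Y'$, then $\mathcal B_{Y'}$ is the inductive limit of the $\mathcal B_{Y_n}$. The K-theory $h(Y')$ of the mapping cone of $\varphi_{Y'}$ therefore has Mayer--Vietoris sequences and is continuous under decreasing intersections.

We show by induction on $d$ that $h(Y\cap C)=0$ for every closed box $C$ of dimension $d$. The case $d=0$ is the hypothesis. For $d>0$, cut $C$ into two halves along its longest side. They meet in a box of dimension $d-1$, so a non-zero class remains non-zero on one of them. Repeating this, we find boxes shrinking to a point on all of which the class is non-zero. This contradicts continuity.
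\end{proof}

\subsection{Representation theory of graded Hecke algebras}
Let $\Lambda$ be a lattice and $\fa=\Lambda\otimes\R$. Let $W\rtimes R$ be a finite group of automorphisms of $\Lambda$, where $W$ is the Weyl group of a reduced root system in $\Lambda$ and $R$ preserves a set of positive roots. Fix an invariant real function $k$ on the roots and a $2$-cocycle $\natural$ of $R$.

The twisted graded Hecke algebra $\mathbb H$ is, as a vector space, the tensor product of the algebra of complex polynomial functions on $\fa^*$ and the algebra $\C[W]\rtimes\C[R,\natural]$, whose basis we denote by $(T_\gamma)$. Both are subalgebras, and for a polynomial $\xi$,
\begin{equation}\label{graded}
T_s\xi-s(\xi)T_s=k_h\,\frac{s(\xi)-\xi}{h},\qquad T_r\xi=r(\xi)T_r .
\end{equation}
Here $s$ is the reflection in a simple root $h$, and $r\in R$. A finite-dimensional $\mathbb H$-module is \emph{real tempered} if its weights lie in $\fa^*$ and are non-positive on the closed positive Weyl chamber of $\fa$.

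\begin{theorem}[Solleveld]\label{basis}
There are finitely many simple real tempered $\mathbb H$-modules. Their restrictions to $\C[W]\rtimes\C[R,\natural]$ form a $\Z$-basis of the Grothendieck group of this semisimple algebra.
\end{theorem}

For trivial $\natural$, see \cite[\S1]{SolK}. The twisted case follows by passing to a finite central extension of $R$ and fixing a central character; see also \cite[\S9]{SolEnd} and \cite[\S2]{SolHH}. These references use left modules. The anti-isomorphism $\xi\mapsto\xi$, $T_\gamma\mapsto T_\gamma^{-1}$, which inverts the cocycle, converts them into right modules.

\section{The algebras attached to a Bernstein block}

We now introduce the two ends of the deformation, and describe the block in a form that can be deformed.

\begin{convention}
We fix a Levi subgroup $M$ and an irreducible unitary supercuspidal representation $(\sigma,V)$ of $M$, and put $\fs=[M,\sigma]$. Let $\mathcal P(M)$ be the set of parabolic subgroups with Levi factor $M$, and fix $P\in\mathcal P(M)$. Let $W(M)=N_G(M)/M$. We choose a special maximal compact subgroup $K$ in good position, so that every $w\in W(M)$ has a representative $\tilde w\in K$.

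The Harish-Chandra map embeds $\Lambda=M/M^1$ as a lattice in $\fa=\fa_M$, which carries a $W(M)$-invariant inner product. The torus of unramified characters and its coordinate ring are
$$X=\Hom(\Lambda,\C^\times)=\Xu\times\exp\fa^*,\qquad B=\C[\Lambda],$$
where $\Xu$ consists of the unitary characters and $(\exp\lambda)(m)=e^{\lambda(m)}$. Finally,
$$\Gamma=\{(w,\chi)\in W(M)\times\Xu : w\sigma\cong\sigma\otimes\chi\}.$$
This finite group acts faithfully on $X$ by $(w,\chi)x=\chi\,w(x)$. We always write $w$ for the image in $W(M)$ of $\gamma\in\Gamma$, and we put $Y=\Xu/\Gamma$.
\end{convention}

\subsection{The progenerator and the reduced C*-algebra}
Let $M$ act on $B$ by translations, and put $\Pi_Q=i_Q(V\otimes B)$ for $Q\in\mathcal P(M)$. This is the free $B$-module of algebraic families $x\mapsto\phi(x)\in i_Q(\sigma\otimes x)$. We use the following theorems of Bernstein \cite[Chapter VI]{Renard}. The representation $\Pi=\Pi_P$ is a finitely generated projective generator of the block $\fs$. The algebra $E=\End_G(\Pi)$ is finite over its center $B^\Gamma$. Moreover,
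\begin{equation}\label{adjoint}
\Hom_G(\Pi_Q,\pi)=\Hom_M(V\otimes B,r_{\bar Q}\pi).
\end{equation}
We write $L(\pi)$ for the $E$-module $\Hom_G(\Pi,\pi)$.

If $\mathcal H$ is the Hecke algebra of $G$, then $\Pi\cong\mathcal H^np$ for an idempotent $p\in M_n(\mathcal H)$. Thus $E$ is a dense subalgebra of
$$A=\big(pM_n(C^*_r(G))p\big)^{\mathrm{op}}.$$
Since $p$ is similar to a projection, $A$ is isomorphic to a unital C*-algebra. Since $\Pi$ is a generator, $p$ is full in $M_n(C^*_r(G)^\fs)$, so
\begin{equation}\label{morita}
\K_*(A)=\K_*(C^*_r(G)^\fs).
\end{equation}
The irreducible representations of $A$ are the $L(\pi)$, for $\pi$ an irreducible tempered representation in the block. The center $B^\Gamma$ maps to the center of $A$, so $A$ is a C*-algebra over a compact subset of $X/\Gamma$. Through the projection $X\to\Xu$, it is also an algebra over $Y$.

\subsection{The analogue of the motion group}
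For $\gamma=(w,\chi)\in\Gamma$, choose a unitary $\rho_\gamma$ on $V$ such that $\rho_\gamma\sigma(\tilde w^{-1}m\tilde w)=\chi(m)\sigma(m)\rho_\gamma$. The formula
$$(\Phi_\gamma\phi)(\gamma x)(g)=\rho_\gamma\,\phi(x)(\tilde w^{-1}g)$$
defines $G$-isomorphisms $\Phi_\gamma:\Pi_Q\to\Pi_{wQ}$ with $\Phi_\gamma b=\gamma(b)\Phi_\gamma$ for $b\in B$. Unramified characters are trivial on $M\cap K$, so Schur's lemma gives
$$\Phi_\gamma\Phi_{\gamma'}=\natural(\gamma,\gamma')\Phi_{\gamma\gamma'}$$
with constants $\natural(\gamma,\gamma')$ of modulus one. This is the cocycle in \eqref{conj}, and we put
$$A_0=C(\Xu)\rtimes_\natural\Gamma.$$
By Frobenius reciprocity, the same formula identifies $B\rtimes_\natural\Gamma$ with the endomorphism algebra of the representation of $N_G(M)$ induced from $V\otimes B$. In this sense $N_G(M)$ is the motion group of the block.

\subsection{Intertwining operators}
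For a reduced root $\alpha$ of the split center of $M$, let $M_\alpha\supset M$ be the corresponding Levi subgroup. Let $h_\alpha$ be the primitive element of $\Lambda$ orthogonal to $\ker\alpha$ on which $\alpha$ is positive. If $N_{M_\alpha}(M)/M$ is non-trivial, its non-trivial element $s_\alpha$ acts on $\fa$ as the reflection in $\ker\alpha$. Every reflection in $W(M)$ is of this form.

We need the following facts about the standard intertwining operators, due to Harish-Chandra and Silberger. See \cite[\S IV]{Wald}, \cite[\S\S5.4--5.5]{Sil1}, \cite{Sil2,Sil3}, and the summary in \cite[\S1]{Hei}.

\begin{enumerate}[label=(I\arabic*),leftmargin=1cm]
\item The operators $J_{Q'|Q}:\Pi_Q\to\Pi_{Q'}\otimes_B\C(X)$ are $B$-linear and $G$-equivariant, and they are non-zero at every point where they are regular. Up to positive constants, they are multiplicative along minimal galleries in $\mathcal P(M)$ and satisfy $\Phi_\gamma J_{Q'|Q}=J_{wQ'|wQ}\Phi_\gamma$.

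\item If $Q$ and $Q'$ are adjacent across $\ker\alpha$, then $J_{Q'|Q}$ is induced from $M_\alpha$, and $J_{Q|Q'}J_{Q'|Q}$ is a rational function $j_\alpha=j_{-\alpha}$. Up to a positive constant,
$$j_\alpha=\prod_{a}\frac{(z_a-e^{-k_a})(z_a^{-1}-e^{-k_a})}{(z_a-1)(z_a^{-1}-1)} .$$
Here $a$ runs over a finite, possibly empty, set, $k_a>0$, and the functions $z_a(x)=\zeta_a\,x(h_\alpha)$ have distinct constants $\zeta_a$ of modulus one. (This is Silberger's formula, split into linear factors.) The poles of $J_{Q'|Q}$ are simple and lie on the irreducible hypersurfaces $D_a=\{z_a=1\}$.

\item Let $x\in\Xu$. If $j_\alpha$ has a pole at $x$, then $x$ is fixed by an element of $\Gamma$ above $s_\alpha$, and the representation of $M_\alpha$ induced from $\sigma\otimes x$ is irreducible. If $x$ is fixed by an element $s$ above $s_\alpha$ and $j_\alpha$ is regular at $x$, then for $Q$ adjacent to $\ker\alpha$ the operator $J_{Q|s_\alpha Q}\Phi_s$ is not scalar at $x$.
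\end{enumerate}

Let $\sD$ be the set of all the indices $a$ in (I2), for all $\alpha$, and put $h_a=h_\alpha$. We write $-a$ for the index with $z_{-a}=z_a^{-1}$. The group $\Gamma$ permutes $\sD$, with $z_{\gamma a}=\gamma(z_a)$ and $k_{\gamma a}=k_a=k_{-a}$. By (I3), each $D_a$ is fixed pointwise by a unique reflection $s_a\in\Gamma$.

Let $\sD(Q)$ consist of the indices whose root is positive for $Q$. Put $\sD^+=\sD(P)$ and $\Inv(\gamma)=\sD^+\setminus\gamma\sD^+$. For $t\in\C$, define
$$c_a^t=\frac{z_a-e^{-tk_a}}{z_a-1},\qquad C_\gamma^t=\prod_{a\in\Inv(\gamma)}c_a^t .$$
Each $e^{k_a}$ is a real power of the cardinality $q$ of the residue field, so $c_a^t$ results from $c_a^1$ by the substitution $q\mapsto q^t$. Note that $c_a^0=1$, and that
\begin{equation}\label{Ccocycle}
C_\gamma^t\;\gamma(C^t_{\gamma'})=C^t_{\gamma\gamma'}\prod_{a\in\Inv(\gamma)\setminus\Inv(\gamma\gamma')}c_a^t\,c_{-a}^t .
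\end{equation}

\begin{lemma}\label{normalized}
There are positive multiples $N_\gamma$ of $(C^1_\gamma)^{-1}J_{P|wP}\Phi_\gamma$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $N_\gamma b=\gamma(b)N_\gamma$ and $N_\gamma N_{\gamma'}=\natural(\gamma,\gamma')N_{\gamma\gamma'}$.
\item Each $N_\gamma$ is regular and invertible at every point of $\Xu$.
\item Let $s\in\Gamma$ be a reflection fixing an irreducible hypersurface $D$ pointwise, and let $x$ be a general unitary point of $D$. Then $N_s(x)$ is scalar if and only if $D$ is one of the $D_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_{Q'|Q}$ be $J_{Q'|Q}$ divided by the product of the $c_a^1$ for $a\in\sD(Q')\setminus\sD(Q)$. By (I1) and (I2), up to positive constants, we have $N_{Q''|Q'}N_{Q'|Q}=N_{Q''|Q}$ for all triples, and these operators are compatible with the $\Phi_\gamma$. Hence the $N_{P|wP}\Phi_\gamma$ satisfy (i) up to a positive cocycle. Such a cocycle on a finite group is a coboundary, and we remove it by rescaling.

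For adjacent parabolic subgroups the normalization cancels the poles and creates no new pole on $\Xu$. So all the $N_{Q'|Q}$ are regular, hence invertible, on $\Xu$. This gives (ii).

In (iii), $D$ is a unitary translate of a subtorus, so its unitary points are Zariski dense in it. Let $s$ lie above $s_\alpha$ and choose $Q$ adjacent to $\ker\alpha$. Then $N_s$ is proportional to $N_{P|Q}(N_{Q|s_\alpha Q}\Phi_s)N_{Q|P}$. The middle factor is induced from $M_\alpha$, and (I3) applies.
\end{proof}

Since $N_{s_a}^2$ is constant and $D_a\cap\Xu$ is connected, the scalar in (iii) is constant along $D_a$. Let $\tau_a$ be the multiple of $N_{s_a}$ which equals the identity on $D_a$. Then
\begin{equation}\label{tau}
\tau_a^2=1,\qquad \tau_{-a}=\tau_a,\qquad N_\gamma\tau_aN_\gamma^{-1}=\tau_{\gamma a}.
\end{equation}

\subsection{A description by zeros and residues}
Consider a sum $e=\sum_\gamma f_\gamma N_\gamma$ with meromorphic coefficients. Given $a\in\sD$ and $\gamma\in\Gamma$, define $g_0$ and $g_1$ by
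$$f_\gamma N_\gamma+f_{s_a\gamma}N_{s_a\gamma}=(g_0+g_1\tau_a)N_\gamma .$$
We introduce two conditions on $e$, the first of which depends on $t$.
\begin{enumerate}[label=(R\arabic*),leftmargin=1.1cm]
\item For every $\gamma$, the function $f_\gamma/C_\gamma^t$ has no pole outside the $D_a$.
\item For every $a$ and $\gamma$, the functions $(z_a-1)g_1$ and $g_0+g_1$ have no pole along $D_a$.
\end{enumerate}
We call $e$ \emph{regular at $x$} if $e\phi$ is regular at $x$ for all $\phi\in\Pi$.

\begin{proposition}\label{residue}
Condition \textup{(R2)} holds if and only if $e$ is regular at the general points of all the $D_a$. The algebra $E$ consists of the sums with rational coefficients that satisfy \textup{(R1)} for $t=1$ and \textup{(R2)}.
\end{proposition}

\begin{proof}
Every element of $E$ is uniquely a combination of the operators $J_{P|wP}\Phi_\gamma$ with rational coefficients. This follows from the geometric lemma; see \cite[\S5]{SolEnd}. Since $\Pi$ is free over $B$, such a combination lies in $E$ if and only if it is regular at a general point $x$ of every irreducible hypersurface $D$.

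The operator $e$ commutes with $\Gamma$-invariant functions, so regularity can be tested on germs of holomorphic families along $\Gamma x$. Such germs can be prescribed independently at the points of the orbit. Hence $e$ is regular at $x$ if and only if its partial sum over each coset $\Gamma_x\gamma$ is. The stabilizer $\Gamma_x$ is trivial or is generated by a reflection $s$ fixing $D$. In the second case we take $x$ unitary.

Suppose that $\Gamma_x$ is trivial. Then $D$ is not one of the $D_a$, and $J_{P|wP}\Phi_\gamma$ is regular and non-zero at $x$. So $f_\gamma N_\gamma$ is regular at $x$ exactly when $f_\gamma/C_\gamma^1$ is.

Suppose that $\Gamma_x=\{1,s\}$ and that $D$ is not one of the $D_a$. Then $N_\gamma$ and $C^1_\gamma$ are invertible at $x$, and $1$ and $N_s(x)$ are linearly independent. By inspection of the leading polar terms, the partial sum is regular exactly when both of its coefficients are. This is again (R1).

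Suppose finally that $D=D_a$. As $N_\gamma$ is invertible at $x$, we have to consider
$$e'=g_0+g_1\tau_a=(g_0+g_1)+g_1(\tau_a-1).$$
The operator $(z_a-1)^{-1}(\tau_a-1)$ is regular at $x$, because $\tau_a\phi-\phi$ vanishes on $D_a$. So (R2) implies that $e'$ is regular. Conversely, if $e'$ is regular then so is
$$e'z_a-z_ae'=g_1(z_a^{-1}-z_a)\tau_a .$$
Hence $(z_a-1)g_1$ is regular, and then so is $g_0+g_1$.
\end{proof}

\section{The deformation field}

We first let $t$ vary in Proposition \ref{residue}, which gives an analytic family of algebras. Its specializations, globally and after magnification near a unitary point $u$, are summarized below. The notation is explained in the next subsection.

\begin{center}
\begin{tabular}{|c|c|c|}
\cline{2-3}
\multicolumn{1}{c|}{} & over $X$ & near $u\exp\fa^*$\\
\hline
$t=1$ & $E$ & $\mathbb H_u$\\
\hline
$t=0$ & $B\rtimes_\natural\Gamma$ & $\C[\fa^*]\rtimes_\natural\Gamma_u$\\
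\hline
\end{tabular}
\end{center}

\noindent We then complete this family to a Banach algebra.

\subsection{The analytic Mackey field}
Let $\mathcal O$ be the sheaf of holomorphic functions on $X\times\C$, with $t$ the second coordinate and $\Gamma$ acting on the first factor.

\begin{definition}
We denote by $\sE$ the sheaf of left $\mathcal O$-modules consisting of the sums $\sum f_\gamma N_\gamma$, with $f_\gamma$ meromorphic in $(x,t)$, that satisfy (R1) and (R2). In these conditions $D_a$ now stands for $D_a\times\C$.
\end{definition}

The sections of $\sE$ over a $\Gamma$-stable open set form an algebra. Indeed, (R1) is preserved under products by \eqref{Ccocycle}. Condition (R2) is preserved because it expresses the regularity of an operator, by the proof of Proposition \ref{residue} with $t$ as a parameter.

Fix $u\in\Xu$ and put
$$\sD_u=\{a\in\sD: z_a(u)=1\},\qquad \sD_u^+=\sD_u\cap\sD^+.$$
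The primitive vectors $h_a$, for $a\in\sD_u$, are permuted by $\Gamma_u$, and the $s_a$ act on $\Lambda$ as the corresponding reflections. So they form a reduced root system, with positive roots $\sD_u^+$. If $W_u$ is its Weyl group, then $\Gamma_u=W_u\rtimes R_u$, where $R_u$ is the stabilizer of $\sD_u^+$.

For a small $\delta>0$, consider
$$U=\{u\exp\lambda:\lambda\in\fa^*_\C,\ |\mathrm{Im}\,\lambda|<\delta\},\qquad \Delta=\{t\in\C:|\mathrm{Im}\,t|<\delta\}.$$
We choose $\delta$ so that $\lambda$ is a coordinate on $U$, the translates of $U$ under $\Gamma/\Gamma_u$ are disjoint, and on $U\times\Delta$ the following holds: $c_a^t$ is a unit if $a\notin\sD_u$, and is $(h_a+tk_a)/h_a$ times a unit if $a\in\sD_u$. The characteristic function $1_u$ of $U$ is a section of $\sE$ over $\Gamma U\times\Delta$.

The braid relation between two simple reflections says that an alternating product conjugates one of them to one of them. By \eqref{tau}, the $\tau_a$ for $a$ simple in $\sD_u^+$ therefore satisfy the Coxeter relations of $W_u$. For such $a$, put
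$$T_{s_a}=\Big(\tau_a+tk_a\,\frac{\tau_a-1}{h_a}\Big)1_u,$$
and put $T_r=N_r1_u$ for $r\in R_u$. The $T_{s_a}$ are the usual expressions for the generators of a graded Hecke algebra in the crossed product of $W_u$ with the rational functions \cite[\S5]{Lusztig}. They satisfy the Coxeter relations and \eqref{graded} with parameter $tk$, and $T_r$ conjugates $T_{s_a}$ to $T_{s_{ra}}$.

We thus obtain elements $T_\gamma$ for all $\gamma\in\Gamma_u$. Their span is an algebra, which setting $t=0$ identifies with $\C[\Gamma_u,\natural]$. Together with the polynomials in $(\lambda,t)$, they generate a twisted graded Hecke algebra $\mathbf H_u$ over $\C[t]$. We write $\mathbb H_u$ for its specialization at $t=1$.

\begin{proposition}\label{local}
The following holds.
\begin{enumerate}[label=(\roman*)]
\item Over $U\times\Delta$, the $T_\gamma$ form a basis of the left $\mathcal O$-module $1_u\sE1_u$.
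\item Over $\Gamma U\times\Delta$, the algebra $\sE$ is a matrix algebra of size $[\Gamma:\Gamma_u]$ over $1_u\sE1_u$.
\item The sheaf $\sE$ is locally free near $X\times[0,1]$. Its restrictions to $t=1$ and $t=0$ are the analytifications of $E$ and $B\rtimes_\natural\Gamma$.
\end{enumerate}
\end{proposition}

At $t=1$, the first two statements are a form of Solleveld's local model \cite{SolEnd}. The triangularity argument below comes from \cite{GKV}.

\begin{proof}
(i) The elements $T_{s_a}$ and $T_r$ satisfy (R1) and (R2), so all the $T_\gamma$ are sections of $\sE$. Put $\ell(\gamma)=|\Inv(\gamma)\cap\sD_u|$. Then $T_\gamma$ is a unit times $C_\gamma^tN_\gamma$, plus terms of smaller length. In particular the $T_\gamma$ are independent.

Let $\sum f_\gamma N_\gamma$ be a section of $1_u\sE1_u$, and let $\gamma$ have maximal length among those with $f_\gamma\neq0$. We claim that $f_\gamma/C_\gamma^t$ is holomorphic. By (R1), only the $D_a$ with $a\in\sD_u^+$ need attention. If $a\in\Inv(\gamma)$, then $C_\gamma^t$ has a simple pole along $D_a$, and by (R2) the pole of $f_\gamma$ is at most simple. If $a\notin\Inv(\gamma)$, then $\ell(s_a\gamma)>\ell(\gamma)$, so $g_1=0$, and (R2) says that $f_\gamma=g_0$ has no pole. This proves the claim. We subtract a holomorphic multiple of $T_\gamma$ and conclude by induction.

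(ii) Each coset in $\Gamma/\Gamma_u$ contains an element $\gamma_i$ with $\gamma_i\sD_u^+\subset\sD^+$. Then $C^t_{\gamma_i}$ is a unit on $\gamma_iU\times\Delta$, and $C^t_{\gamma_i^{-1}}$ is a unit on $U\times\Delta$. So $N_{\gamma_i}1_u$ and $1_uN_{\gamma_i}^{-1}$ are sections of $\sE$. The products $N_{\gamma_i}1_uN_{\gamma_j}^{-1}$ form a system of matrix units.

(iii) Local freeness follows from (i) and (ii). At $t=0$, each $T_\gamma$ becomes a constant multiple of $N_\gamma$, which identifies the restriction. For $t=1$, the proofs of (i) and (ii) apply unchanged to the sheaf on $X$ defined by (R1) and (R2) with $t=1$. That sheaf thus has the same local bases as the restriction of $\sE$. The two conditions are algebraic and $B$-linear in the coefficients, so they commute with analytification. Proposition \ref{residue} identifies the sheaf with the analytification of $E$.
\end{proof}

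\subsection{Tempered modules}
Let $\pi$ be irreducible, with infinitesimal character in $\Gamma u\exp\fa^*$. Holomorphic functions act on the finite-dimensional module $L(\pi)$ through their jets. By Proposition \ref{local}, the map $\pi\mapsto L(\pi)1_u$ is a bijection from the classes of such $\pi$ onto the simple $\mathbb H_u$-modules with weights in $\fa^*$. The next lemma is also found in \cite[\S9]{SolEnd}; we prove it in our normalization.

\begin{lemma}\label{tempered}
The representation $\pi$ is tempered if and only if $L(\pi)1_u$ is real tempered.
\end{lemma}

\begin{proof}
For $Q\in\mathcal P(M)$, let $\wt_Q$ be the set of $\lambda\in\fa^*$ such that $u\exp\lambda$ is a $B$-weight of $\Hom_G(\Pi_Q,\pi)$. By \eqref{adjoint}, this means that $\sigma\otimes u\exp\lambda$ occurs in $r_{\bar Q}\pi$. Up to conjugation by $W(M)$, these are all the supercuspidal constituents of the Jacquet modules of $\pi$. Casselman's criterion \cite[\S III.2]{Wald} therefore says that $\pi$ is tempered if and only if, for every $Q$, the elements of $\wt_Q$ are non-positive on the closed chamber $\mathcal C_Q\subset\fa$ of $Q$.

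Call $Q$ \emph{good} if $\sD(Q)\cap\sD_u=\sD_u^+$. In that case (I1) and (I2) show that $J_{Q|P}$ is regular and invertible along $u\exp\fa^*$, so $\wt_Q=\wt_P$. For $\gamma\in W_u$, the isomorphism $\Phi_\gamma$ gives $\wt_{wQ}=w(\wt_Q)$. Every $Q$ is $W_u$-conjugate to a good one, so only the good ones need to be tested. Their chambers $\mathcal C_Q$ fill out the closed positive chamber of $W_u$. Since $\wt_P$ is the set of weights of $L(\pi)1_u$, the lemma follows.
\end{proof}

Together with Theorem \ref{basis}, this shows that the fiber of $A$ at $y=\Gamma u\in Y$ is finite-dimensional:
\begin{equation}\label{Ay}
A_y=\prod_\pi\End L(\pi),
\end{equation}
where the $L(\pi)1_u$ run over the simple real tempered $\mathbb H_u$-modules. Here and below, endomorphisms are written on the right.

\subsection{Construction of the field}
Choose a closed ball $\mathbb B\subset\fa^*$, centered at $0$, such that $\Xu\exp\mathbb B$ contains the infinitesimal characters of all irreducible representations of $A$. Put
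$$\Omega=\Xu\exp\mathbb B\times[0,1].$$
Let $\cV$ be the vector bundle on $\Omega$ given by the locally free sheaf $\sE$, and fix a Hermitian metric on it. Sections of $\sE$ over $\Gamma$-stable open sets act on $\cV$ by right multiplication.

For a $\Gamma$-orbit $\omega\subset\Omega$, let
$$\cE(\omega)\subset\prod_{(x,t)\in\omega}\End\cV_{x,t}$$
be the image of the germs of sections of $\sE$ along $\omega$. These finite-dimensional algebras play the role of the constraints of \cite{GE}.

Suppose that $\omega=\Gamma x\times\{1\}$. By Proposition \ref{local}, $\cV_{x,1}=\C_x\otimes_BE$, and $\cE(\omega)$ is the image of $E$. Let $A(\omega)$ be the fiber of $A$ over $\Gamma x\in X/\Gamma$. A simple $E$-module with central character $\Gamma x$ contains a $B$-eigenvector, so it is a quotient of $\cV_{x',1}$ for some $x'\in\Gamma x$. Hence the map $E\to A(\omega)$ factors through a morphism
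$$\pi_\omega:\cE(\omega)\longrightarrow A(\omega).$$

\begin{definition}
Let $\cE$ be the algebra of pairs $(S,S')$, where $S$ is a continuous section of $\End\cV$ over $\Omega$ and $S'\in A$, such that:
\begin{itemize}[leftmargin=0.7cm]
\item $S|_\omega\in\cE(\omega)$ for every orbit $\omega\subset\Omega$;
\item the image of $S'$ in $A(\omega)$ is $\pi_\omega(S|_\omega)$ for every orbit $\omega$ with $t=1$.
\end{itemize}
\end{definition}

With the norm $\max(\sup\|S\|,\|S'\|)$, this is a Banach algebra over $\Omega/\Gamma$, and hence over $Y$. We define $\ev_1(S,S')=S'$.

On $\Xu\times\{0\}$, the bundle $\cV$ has the basis $(N_\gamma)$. There the first condition says that $S$ is right multiplication by an element $\sum f_\gamma N_\gamma$. The coefficients are continuous, as one sees by applying $S$ to $1$. Restriction to $\Xu\times\{0\}$ therefore defines a morphism $\ev_0:\cE\to A_0$. Both evaluations are bounded and $C(Y)$-linear.

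For $y=\Gamma u\in Y$, let $\Omega_y=\Gamma u\exp\mathbb B\times[0,1]$. Let $\cF_y$ be the Banach algebra of continuous sections $S$ of $\End\cV$ over $\Omega_y$ with $S|_\omega\in\cE(\omega)$ for all orbits $\omega\subset\Omega_y$.

\begin{lemma}\label{fiber}
Restriction to $\Omega_y$ induces an isomorphism $\cE_y\to\cF_y$.
\end{lemma}

\begin{proof}
The functions $y\mapsto\sup_{\Omega_y}\|S\|$ and $y\mapsto\|S'_y\|$ are upper semicontinuous. Multiplying by cutoff functions on $Y$, we see that the quotient norm of $(S,S')$ in $\cE_y$ is their maximum at $y$. By \eqref{Ay}, the element $S'_y$ is a linear function of the values of $S$ on finitely many orbits. So the map $\cE_y\to\cF_y$ is injective with closed range.

To prove that the range is dense, it suffices, by a partition of unity on $\Omega/\Gamma$, to show that each $\cE\to\cE(\omega)$ is onto. If $t\neq1$ on $\omega$, take a local section $\tilde e$ of $\sE$ with the required value, and an invariant cutoff function $\psi$ which equals $1$ on $\omega$ and vanishes near $t=1$. Then $(\psi\tilde e,0)\in\cE$. If $t=1$ on $\omega$, the required value is that of some $e\in E$. By Proposition \ref{local}, $e$ extends to a section $\tilde e$ of $\sE$ near $\omega$. For an invariant cutoff function $\psi$, the pair $(\psi\tilde e,\psi|_{t=1}\,e)$ lies in $\cE$ and has the required value.
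\end{proof}

\section{The Mackey analogy for Bernstein blocks}

It remains to compute the K-theory of the fibers $\cF_y$ and to compare it with both ends of the deformation.

\subsection{Contraction of the fibers}
Fix $y=\Gamma u$. The elements $T_\gamma$ define a morphism
$$\iota_u:\C[\Gamma_u,\natural]\longrightarrow1_u\cF_y1_u\subset\cF_y .$$

\begin{proposition}\label{contraction}
The morphism $\iota_u$ induces an isomorphism in K-theory.
\end{proposition}

\begin{proof}
The matrix units of Proposition \ref{local} belong to $\cF_y$, so $\cF_y$ is a matrix algebra over $1_u\cF_y1_u$. It is enough to show that $\iota_u$ is a homotopy equivalence onto this corner.

The corner acts faithfully on the bundle $\cV1_u$. Left multiplication by $N_{\gamma_i}1_u$ identifies the parts of this bundle over $U$ and over $\gamma_iU$, and it commutes with the right action. We may therefore restrict to $u\exp\mathbb B\times[0,1]$, where the $T_\gamma$ trivialize $\cV1_u$.

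For $b\in\mathbf H_u$, let $R(b)(\lambda,t)$ be the matrix of right multiplication by $b$ in this basis. A holomorphic germ acts on the fibers over an orbit through a finite jet, so it acts like a polynomial. Hence $1_u\cF_y1_u$ is the algebra of continuous matrix functions on $\mathbb B\times[0,1]$ that agree on each $\Gamma_u$-orbit with some $R(b)$.

The relations of $\mathbf H_u$ are homogeneous if $t$ and the linear functions of $\lambda$ have degree one and the $T_\gamma$ have degree zero. For $0\le r\le1$, let $\delta_r$ be the endomorphism which multiplies elements of degree $d$ by $r^d$. Then
$$R(b)(r\lambda,rt)=R(\delta_rb)(\lambda,t).$$
It follows that the formula $S^r(\lambda,t)=S(r\lambda,rt)$ defines endomorphisms of $1_u\cF_y1_u$. They depend continuously on $r$, by uniform continuity of $S$, and they fix the constant functions $R(T_\gamma)$. For $r=1$ we get the identity. For $r=0$ we get a retraction onto the span of the $R(T_\gamma)$, which is a faithful copy of $\C[\Gamma_u,\natural]$.
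\end{proof}

\subsection{The K-theory isomorphism}

\begin{theorem}\label{main}
For every connected reductive group $G$ over $F$ and every inertial class $\fs$, the morphisms $\ev_0$ and $\ev_1$ induce isomorphisms in K-theory. Consequently
$$\mu_\fs=\K(\ev_1)\circ\K(\ev_0)^{-1}:\ \K_*\big(C(\Xu)\rtimes_\natural\Gamma\big)\longrightarrow\K_*\big(C^*_r(G)^\fs\big)$$
is an isomorphism of abelian groups, and these two C*-algebras are KK-equivalent.
\end{theorem}

\begin{proof}
The space $Y$ embeds in a Euclidean space by means of invariant functions. By Lemma \ref{fiberwise}, it suffices to consider the fibers at a point $y=\Gamma u$. By Lemma \ref{fiber} and Proposition \ref{contraction}, it then suffices to show that $\ev_0\circ\iota_u$ and $\ev_1\circ\iota_u$ are isomorphisms in K-theory. Their sources and targets are finite-dimensional semisimple algebras, so only $\K_0$ is at stake.

The fiber of $A_0$ at $y$ is $C(\Gamma u)\rtimes_\natural\Gamma$. This is a matrix algebra over its corner $\C[\Gamma_u,\natural]$, and $\ev_0\circ\iota_u$ is the inclusion of that corner. This settles the case of $\ev_0$.

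The fiber of $A$ is given by \eqref{Ay}. Let $\epsilon_\rho$ be a minimal idempotent of $\C[\Gamma_u,\natural]$ belonging to a simple module $\rho$. The rank of $\ev_1\iota_u(\epsilon_\rho)$ on $L(\pi)$ is the multiplicity of $\rho$ in $L(\pi)1_u$. The matrix of $\K_0(\ev_1\circ\iota_u)$ is thus the matrix of these multiplicities. By Lemma \ref{tempered} and Theorem \ref{basis}, it is square and invertible over $\Z$. This settles the case of $\ev_1$, and \eqref{morita} gives $\mu_\fs$.

Both C*-algebras are separable and of type I. By the universal coefficient theorem \cite{RS}, $\mu_\fs$ lifts to a KK-equivalence.
\end{proof}

\begin{proposition}
The isomorphism $\mu_\fs$ does not depend on the choices of $\mathbb B$, $K$, $\tilde w$, $\rho_\gamma$ and $P$.
\end{proposition}

\begin{proof}
Restriction from a larger ball to a smaller one commutes with both evaluations. Changing $K$, $\tilde w$ or $\rho_\gamma$ multiplies $\Phi_\gamma$ and $N_\gamma$ by a unit of $B$. This affects neither (R1) nor the regularity expressed by (R2). It only changes the basis in which the endomorphism algebra of Section 2.2 is written.

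Given a second parabolic subgroup $Q$, repeat the construction with $\Pi_P\oplus\Pi_Q$. For $Q',Q''\in\{P,Q\}$, the role of $N_\gamma$ is played by $N_{Q'|wQ''}\Phi_\gamma$, and that of $\Inv(\gamma)$ by $\sD(Q')\setminus\gamma\sD(Q'')$. Near $u$, choose $\gamma\in W_u$ carrying $\sD(Q)\cap\sD_u$ to $\sD_u^+$. Then $N_{P|wQ}\Phi_\gamma1_u$ has no inversion in $\sD_u$, so it provides further matrix units in Proposition \ref{local}. All the arguments go through. We obtain a field with $M_2(A_0)$ at $t=0$, whose two diagonal corners are the fields built from $P$ and from $Q$. The two corner inclusions of $A_0$ agree in K-theory, and those at $t=1$ are compatible with \eqref{morita}. So the two isomorphisms coincide.
\end{proof}

\begin{remark}
Summing over $\fs$ expresses $\K_*(C^*_r(G))$ in terms of the normalizers of the Levi subgroups of $G$. By the Baum--Connes conjecture for $G$, proved by Lafforgue \cite{Laf}, the same formula computes the $G$-equivariant K-homology of the extended Bruhat--Tits building. Unlike \cite{GE}, we do not realize the isomorphism by an embedding of C*-algebras; our argument only produces the two evaluation maps.
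\end{remark}

\begin{remark}
We close with a block whose K-theory has torsion. Let $G=\mathrm{SL}_6(F)$, and let $M$ be the Levi subgroup with blocks of sizes $1,1,4$. We identify $M$ with $F^\times\times\mathrm{GL}_4(F)$ through the first and last blocks. The non-trivial element of $W(M)$ sends $\theta\otimes\pi$ to $\theta^{-1}\otimes\pi\theta^{-1}$.

Let $\eta$ be a ramified quadratic character of $F^\times$, and $\chi$ an unramified character of order $4$. Let $F'/F$ be the cyclic quartic extension attached to $\eta\chi^{-1}$. Let $\pi$ be automorphically induced from a unitary character $\xi$ of $F'^\times$ such that $\xi/\xi^g$ is ramified for every $g\ne1$ in the Galois group. Then $\pi$ is supercuspidal, $\pi\eta\cong\pi\chi$, and the unramified characters fixing $\pi$ are $1$ and $\chi^2$.

Take $\sigma=\eta\otimes\pi$, and identify unramified characters with their values at a uniformizer. The unitary twists $\eta x\otimes\pi x'$ are parametrized by the pairs $(x,z)$ with $z=x'^2/x$. In these coordinates $W(M)$ acts by $(x,z)\mapsto(x^{-1},-z)$. So $\Gamma$ acts freely on $\Xu$, and $Y$ is a Klein bottle. Since $H^3(Y,\Z)=0$, the algebra $A_0$ is Morita equivalent to $C(Y)$, and
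$$\K_0\big(C^*_r(G)^\fs\big)\cong\Z\oplus\Z/2\Z,\qquad \K_1\big(C^*_r(G)^\fs\big)\cong\Z .$$
\end{remark}

\end{document}
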